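\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\cp}{\check{\mathfrak p}}
\newcommand{\cq}{\check{\mathfrak q}}
\newcommand{\cm}{\check{\mathfrak m}}
\newcommand{\cn}{\check{\mathfrak n}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
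\newcommand{\fL}{\mathfrak L}
\newcommand{\Nilp}{\mathrm{Nilp}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Cliff}{Cliff}

\title{Compactified Eisenstein series as local cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We describe the compactified geometric Eisenstein series for any parabolic subgroup of any reductive group, over a smooth projective complex curve. The Langlands equivalence turns it into local cohomology, supported on the dual parabolic subalgebra, of a functor that depends only on the Levi subgroup. For arbitrary cuspidal data, every constant term is then the local cohomology of a spinor bundle on the monodromy-fixed locus in the cotangent bundle of a dual flag variety. This gives, for D-modules, the categorification proposed by Kazhdan and Okounkov. We also prove the functional equation for non-principal Eisenstein series, left open by Braverman and Gaitsgory, and a corrected form of their conjecture on simplicity of regular Eisenstein series.
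\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The compactified Eisenstein series}
Over a function field, the normalized Eisenstein series attached to parabolic subgroups with a common Levi factor are expansions of one rational function in different regions. Kazhdan and Okounkov \cite{KO} write the resulting products of $L$-functions as indices of spinor bundles on Galois-fixed loci in symplectic varieties, and propose to lift these identities to cohomology. They do so for $PGL_2$, where the constant term becomes local cohomology on $T^*\mathbb P^1$. Chaban \cite{Ch} treats the mirabolic series of $GL_{n+1}$ and finds the resolved $A_n$-surface. In genus zero a related description of stalks was conjectured in \cite{FFKM}. In this paper we show that the Eisenstein functor itself is a local cohomology, for all groups and all parabolic subgroups.

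Let $C$ be a smooth connected projective curve over $\C$, let $G$ be a connected reductive group, and let $P$ be a parabolic subgroup with Levi factor $M$. Drinfeld's compactification
\[
\Bun_M\xleftarrow{\ \tilde q\ }\widetilde{\Bun}_P\xrightarrow{\ \tilde p\ }\Bun_G
\]
defines a functor on D-modules \cite{BG1}:
\[
\Eis_P\colon D(\Bun_M)\to D(\Bun_G),\qquad
\cF\mapsto \tilde p_*(\mathrm{IC}\otimes^!\tilde q^{\,!}\cF).
\]
We always include in $\Eis_P$ the usual translation by $\rho_P(\omega_C)$ and cohomological shift (Subsection~\ref{sub:L}).

On the dual side we have Lie algebras $\cp=\cm\oplus\cn\subset\cg$ and derived stacks of de Rham local systems $Y=\LS_{\check M}$ and $Z=\LS_{\check G}$. Fix $x\in C$, and let $\varpi\colon R\to Z$ classify local systems framed at $x$. The induction map $\iota\colon Y\to Z$ factors as
\[
Y\xrightarrow{\ i\ }R/\check M\xrightarrow{\ \pi\ }R/\check G=Z,
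\]
with $i$ a closed embedding and $\pi$ smooth and affine. An ind-coherent sheaf on $R$ has a singular support in $R\times\cg$ \cite{AG}. For a subspace $\fa\subset\cg$, let $\Gamma_\fa$ be the functor of local cohomology with singular support in $R\times\fa$.

\subsection{Main results}
\subsubsection{The Eisenstein functor}
Let $\LL_G\colon D(\Bun_G)\to\IndCoh_\Nilp(Z)$ be the Langlands equivalence.

\begin{theorem}[Dual description of the Eisenstein functor]\label{thm:main}
For all $G$ and $P$ there is an isomorphism of $\QCoh(Z)$-linear functors
\[
\LL_G\circ\Eis_P\ \cong\ \pi_*\circ\Gamma_{\cp}\circ i_*\circ\LL_M .
\]
\end{theorem}

The parabolic enters only through the support condition. Thus $i_*$ plays the role of the rational function, and $\Gamma_{\cp}$ that of its expansion. A compactified spectral Eisenstein functor already appears in \cite[\S\S12, 14]{GLC3}, along with an enhanced compatibility theorem based on the semi-infinite Satake equivalence. What is new here is the local cohomology form, on which all our applications rest.

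We start from the known comparison of the two sides in $\QCoh(Z)$. This loses the non-tempered part, which carries the poles. We recover it by showing that both sides satisfy the same bound on weights, and that a graded Nakayama lemma holds for objects with this bound.

\subsubsection{Cuspidal data and symplectic duality}
Let $\sigma$ be an irreducible $\check M$-local system; when $M$ is a torus, $\sigma$ is arbitrary. Let $\cF_\sigma\in D(\Bun_M)$ be its cuspidal Hecke eigensheaf, the one corresponding to $\sigma_*\C\in\QCoh(Y)$. Choose a framing, which gives a point $z\in R$. Let $\Pi\subset\check M$ be the Zariski closure of the monodromy, and $S$ its centralizer in $\check G$. Put
\[
\fs=\operatorname{Lie}S,\qquad \fu=\fs\cap\cn,\qquad
\fL=R\Gamma(C,\cg_\sigma),\qquad \fh=H^*(\fL).
\]
Then $\fu$ is a maximal nilpotent subalgebra of $\fs$, $\fL$ is a DG Lie algebra, and $\Sym\fh^2=\C[\fs]$.

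\begin{theorem}[Eisenstein series of a cuspidal eigensheaf]\label{thm:eigen}
We have $\LL_G\Eis_P(\cF_\sigma)\cong\varpi_*\Gamma_\fu(\C_z)$. The DG Lie algebra $\fL$ acts on $\Eis_P(\cF_\sigma)$, and for compact $c\in D(\Bun_G)$ there is a functorial isomorphism of $\fL$-modules
\[
\RHom\bigl(c,\Eis_P(\cF_\sigma)\bigr)\cong R\Gamma_\fu N(c),\qquad
N(c)=\RHom(\LL_Gc,\varpi_*\C_z).
\]
The module $N(c)$ is independent of $P$, and its cohomology is finitely generated over $\C[\fs]$.
\end{theorem}

For $P=B$ an action of $\fL$ was conjectured by Campbell \cite[Conjecture 1.5.1]{Ca}, who suggested deriving it from the Langlands equivalence. The expectation goes back to Drinfeld; see \cite{BG2}.

Let $Q$ be any parabolic, with Levi factor $M_Q$, and let $\CT_Q$ be the constant term functor, right adjoint to the non-compactified Eisenstein functor \cite{DG2}. For a vector bundle $\cW$ on $\LS_{\check M_Q}$, put
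\[
\CT_Q(\mathcal A;\cW)=\Hom^*\bigl(\LL_{M_Q}^{-1}\cW^\vee,\ \CT_Q\mathcal A\bigr).
\]
For $Q=B$ and suitable line bundles $\cW$, these are the fibers of the constant term at the points of $\Bun_T$. In general they include the Whittaker coefficients of its Hecke translates.

Let $X^\vee=T^*(\check G/\check Q)$ and $\Phi=(\check G/\check Q)^\Pi$. The fixed locus $(X^\vee)^\Pi=T^*\Phi$ has a moment map $\mu$ to $\fs$, and $L=\mu^{-1}(\fu)$ is Lagrangian. It also carries the orthogonal bundle $H^1(C,(TX^\vee)_\sigma)$, with a spinor bundle $\Spin$. The bundle $\cW$ pulls back to $\Phi$, since a point of $\Phi$ is a reduction of $\sigma$ to $\check Q$.

\begin{theorem}[Symplectic dual description of the constant term]\label{thm:CT}
For all $P$, $Q$, $\sigma$ and $\cW$ there is an isomorphism of graded $\fh$-modules
\[
\CT_Q\bigl(\Eis_P(\cF_\sigma);\cW\bigr)\cong
H^*_L\bigl((X^\vee)^\Pi,\ \Spin\otimes K_\Phi\otimes\cW\bigr).
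\]
On the right, $\fh^2$ acts by functions, $\fh^1$ by Clifford multiplication, and $\fh^0$ by first-order differential operators.
\end{theorem}

\subsubsection{The functional equation and the regular case}
We say that $\cF\in D(\Bun_M)$ \emph{lives over} an open substack $Y^\circ\subset Y$ if $\LL_M\cF$ is the direct image of its restriction to $Y^\circ$.

\begin{theorem}[Functional equation]\label{thm:FE}
Let $P$ and $P'$ be parabolic subgroups with the same Levi factor $M$.
\begin{enumerate}
\item Let $Y^\circ$ be the open substack of local systems $\tau$ for which $\cp_\tau$ and $\cp'_\tau$ have the same horizontal sections in $\cg_\tau$. Then $\Eis_P(\cF)\cong\Eis_{P'}(\cF)$, functorially in $\cF$ living over $Y^\circ$.
\item For every irreducible $\sigma$, in $Y^\circ$ or not, $\Eis_P(\cF_\sigma)\cong\Eis_{P'}(\cF_\sigma)$.
\end{enumerate}
\end{theorem}

For Borel subgroups and regular sheaves this is due to Braverman and Gaitsgory \cite{BG1}. They expected a non-principal version, which their method did not reach; see \cite{Br}. The isomorphism in (2) need not respect the decomposition by components of $\Bun_M$.

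For $M=T$, call $\cF$ \emph{regular} if it lives over the locus $Y^{\mathrm{reg}}$ where $\alpha(\tau)$ is nontrivial for every root $\alpha$ of $\check G$. This is the spectral form of the regularity condition of \cite{BG1}. It does not refer to singularities of D-modules.

\begin{theorem}[Regular Eisenstein series]\label{thm:simple}
Assume that $[G,G]$ is simply connected, and let $\cF$ be a simple holonomic regular D-module on $\Bun_T$. Then $\Eis_B(\cF)$ is semisimple and, in the self-dual normalization, concentrated in degree zero. Its endomorphism algebra has dimension $\#\{w\in W: w\cF\cong\cF\}$. In particular, it is simple exactly when this stabilizer is trivial.
\end{theorem}

Conjecture 2.1.10 of \cite{BG1} predicts perversity and simplicity. Perversity for character sheaves is proved in \cite{BG2}, and we use the decomposition theorem following the idea of Drinfeld recorded there. The stabilizer condition cannot be dropped: for $SL_2$, a character sheaf of order two on the neutral component gives two summands. This is the endoscopic splitting studied in \cite{FW}.

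We note three limits of these results. We work with D-modules, for which the results that we quote are documented, and make no claim about Frobenius over $\mathbb F_q$. The action of $\fL$ is defined spectrally, and we do not compare it with the correspondences of \cite{FFKM,KO,Ch}. Finally, for $n\geq2$ the series of \cite{Ch} has non-cuspidal data and uses the smaller compactification $\overline{\Bun}_P$, so it is not a case of Theorem~\ref{thm:CT}.

\subsection{Organization}
Section~\ref{sec:LS} states the results that we quote. Section~\ref{sec:compare} proves Theorem~\ref{thm:main}, and Section~\ref{sec:operators} proves Theorem~\ref{thm:eigen}. Section~\ref{sec:dual} constructs the spinor bundle, and Section~\ref{sec:CT} matches its local cohomology with the constant term. Section~\ref{sec:FE} proves Theorems~\ref{thm:FE} and~\ref{thm:simple}.

\section{The stack of local systems}\label{sec:LS}

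In this section we fix notation and list the facts that we use about singular support and the Langlands functor.

\subsection{Notation and conventions}
Categories are DG categories, and stacks and functors are derived. We fix a square root of $\omega_C$ to identify half-twisted D-modules with ordinary ones, and an invariant form to identify $\cg^*$ with $\cg$. Thus $\cn^\perp=\cp$. A maximal torus $T\subset M$ matches the parabolics with Levi factor $M$ with those with Levi factor $\check M$.

The character $2\rho_P$ of $M$ is a central cocharacter $\gamma$ of $\check M$. \emph{Weight} always means weight for $\gamma$. The weights of $\cn$ are positive, those of $\cm$ are zero, and those of $\cg/\cp$ are negative. We have $Y=R_M/\check M$, where $R_M\subset R$ is closed and $\gamma$ acts trivially on $R_M$. So sheaves on $Y$ decompose by weight.

The derived scheme $R$ is quasi-projective, and its classical part has a good quotient \cite{Si}. In particular, it has a finite cover by $\gamma$-stable affine open subsets.

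Let $\Psi\colon\IndCoh\to\QCoh$ be the natural functor. It is t-exact and is an equivalence on objects bounded below. On our stacks it has a fully faithful left adjoint $\Xi$. An object killed by $\Psi$ lies in degrees $\leq n$ for every $n$. Applying this to the cone of $\Xi\Psi A\to A$, we get
\begin{equation}\label{eq:psi}
\RHom(A,A')=\RHom(\Psi A,\Psi A')\qquad\text{for all $A$ and all coherent $A'$.}
\end{equation}

\subsection{Singular support}
The scheme $R$ is the derived zero fiber of the residue map to $\cg$ from a smooth stack of framed logarithmic connections \cite[\S10.6]{AG}. This presentation is $\check G$-equivariant and is compatible with the corresponding one for $R_M$. We use the following consequences \cite[\S\S3--9]{AG}; the formalism of local cohomology is that of \cite{BIK}.

\begin{enumerate}
\item[(S1)] The algebra $\Sym\cg$, with $\cg$ in degree $2$, acts equivariantly by natural endomorphisms on the objects of $\IndCoh(R)$, compatibly with restriction to open subsets. The support of this action is the singular support $SS(A)$. It consists of pairs $(\tau,a)$ with $a\in H^0(C,\cg_\tau)\subset\cg$. Direct image from $R_M$ commutes with the operators from $\cm$.

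\item[(S2)] The objects with $SS(A)\subset R\times\fa$ are generated by coherent ones. The right adjoint projector $\Gamma_\fa$ onto them is the composite of the functors $A\mapsto\operatorname{fib}(A\to A[\xi^{-1}])$, where $\xi$ runs through a basis of $\fa^\perp$. We have
\[
\Gamma_\fa\Gamma_{\fa'}=\Gamma_{\fa\cap\fa'},\qquad \Gamma_0=\Xi\Psi,\qquad SS(\Gamma_\fa A)\subset SS(A)\cap(R\times\fa).
\]
If a subgroup $H$ preserves $\fa$, then $\Gamma_\fa$ descends to $R/H$. It is $\QCoh$-linear and commutes with inverse and direct images between such quotients.

\item[(S3)] If $U\subset R$ is affine open and $A,A'\in\Coh(U)$, then $\Hom^*(A,A')$ is finitely generated over $H^0(U,\cO)\otimes\Sym\cg$. A coherent object with zero singular support is perfect. Serre duality $\DD$ preserves the singular support of coherent objects.
\end{enumerate}

The subscript $\Nilp$ imposes the condition that $a$ be nilpotent. The category $\IndCoh_\Nilp(Z)$ is compactly generated by $\Coh_\Nilp(Z)$. For $c\in\Coh_\Nilp(Z)$ and $A\in\IndCoh(R)$, put
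\[
H(c,A)=\Hom^*_R(\varpi^*c,A).
\]
The functor $\varpi_*$ is conservative and preserves nilpotent singular support. Hence the functors $H(c,-)$ detect zero objects of $\IndCoh_\Nilp(R)$.

\subsection{The Langlands functor}\label{sub:L}
Let $\Eis_{P,!}$ be the Eisenstein functor defined by $\Bun_P$. We translate and shift $\Eis_{P,!}$ and $\Eis_P$ as in \cite[\S14]{GLC3}, where the formulas are written for the opposite parabolic. In the diagram $Y\xleftarrow{q}\LS_{\check P}\xrightarrow{p}Z$, the map $p$ is proper and $q$ is quasi-smooth. We use the following results.

\begin{enumerate}
\item[(L1)] The functor $\LL_G$ is a $\QCoh(Z)$-linear equivalence \cite{GLC5}.

\item[(L2)] We have $\LL_G\Eis_{P,!}\cong p_*q^*\LL_M$ \cite[Theorem 14.2.2]{GLC3}.

\item[(L3)] The Hecke structure on $\Eis_P$ makes it $\QCoh(Z)$-linear, and there is a $\QCoh(Z)$-linear isomorphism $\Psi\LL_G\Eis_P\cong\iota_*\Psi\LL_M$. Equivalently, $\Eis_P$ commutes with Hecke functors and preserves the Whittaker coefficient. See \cite[\S\S1.4--1.6]{FH} for the Hecke structure and the local statement, and \cite[\S\S10, 14]{GLC3} for the global one.

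\item[(L4)] The stratification of $\widetilde{\Bun}_P$ by defect gives $\Eis_P(\cF)$ an exhaustive increasing filtration with graded pieces $\Eis_{P,!}(\mathcal U_m\otimes\cF)$, $m\geq0$. Here $\mathcal U_m$ is a perfect complex on $Y$ of weight $-m$; it is a graded piece of the factorization homology of $\cO(\check N_P)$. See \cite[Theorem 1.12]{BFGM} and \cite[\S\S1.5, 1.6]{FH}.
\end{enumerate}

With these conventions, sheaves of weight $w$ on $Y$ correspond to D-modules supported on the $M$-bundles $\mathcal P$ with
\begin{equation}\label{eq:degree}
\deg\mathfrak n_{\mathcal P}=\mathrm{const}-w,
\end{equation}
where $\mathfrak n$ is the nilradical of $\operatorname{Lie}P$. The sign agrees with (L4), since saturating a generalized reduction raises this degree.

\section{Comparison of the two functors}\label{sec:compare}

In this section we introduce a class of objects on which $\Psi$ detects isomorphisms. We then show that both sides of Theorem~\ref{thm:main} belong to it.

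\subsection{Bounded objects}
For $A\in\IndCoh(R/\check M)$, the space $H(c,A)$ is a graded rational $\check M$-module. For a finite-dimensional $\check M$-module $V$ we have
\begin{equation}\label{eq:isotypic}
(V\otimes H(c,A))^{\check M}=\Hom^*_Z\bigl(c,\pi_*(V\otimes A)\bigr).
\end{equation}

\begin{definition}
A vector space graded by weight and degree is \emph{bounded} if its weights are bounded above and each weight space is bounded below in degree. An object $A\in\IndCoh_\Nilp(R/\check M)$ is \emph{bounded} if $H(c,A)$ is bounded for every $c\in\Coh_\Nilp(Z)$.
\end{definition}

Bounded spaces are closed under shifts, subquotients and extensions. Hence bounded objects are closed under cones.

\begin{lemma}\label{lem:nak}
Let $A$ be bounded. Then $\Gamma_{\cp}A=A$. If moreover $\Psi A=0$, then $A=0$.
\end{lemma}

\begin{proof}
A homogeneous $\xi\in\cn$ raises weights, so it is locally nilpotent on $H(c,A)$. Thus $H(c,A[\xi^{-1}])=0$ for all $c$, and $A[\xi^{-1}]=0$. By (S2), this proves the first claim.

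Now choose a homogeneous basis $\xi_1,\dots,\xi_r$ of $\cg$. Put $c_0=\varpi^*c$, and let $c_j$ be the cone of $\xi_j$ acting on $c_{j-1}$, formed $\gamma$-equivariantly. By the long exact sequences, all the spaces $H_j=\Hom_R^*(c_j,A)$ are bounded. The object $c_r$ is coherent and has zero singular support, so it is perfect. If $\Psi A=0$, it follows that $H_r=0$.

Suppose that $H_j=0$. Then $\xi_j$ is bijective on $H_{j-1}$. If $\xi_j$ has nonzero weight, then either $\xi_j$ or its inverse raises weights, which forces $H_{j-1}=0$. If $\xi_j$ has weight zero, its inverse preserves weights and lowers degrees, which again forces $H_{j-1}=0$. By descending induction $H(c,A)=0$ for all $c$, so $A=0$.
\end{proof}

\subsection{The spectral side}

\begin{proposition}\label{pr:spec}
For $F\in\Coh_\Nilp(Y)$, the object $\Gamma_{\cp}i_*F$ is bounded.
\end{proposition}

\begin{proof}
If $(\tau,a)$ lies in its singular support, then $a\in\cp$ by (S2), and the Levi component of $a$ is nilpotent by (S1). Hence $a$ is nilpotent.

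By Mayer--Vietoris, it suffices to bound $\Hom^*_U(\varpi^*c,\Gamma_{\cp}i_*F)$ for a $\gamma$-stable affine open $U\subset R$. Put
\[
K=\Hom^*_U(\varpi^*c,i_*F),\qquad \Lambda_0=H^0(U\cap R_M,\cO),\qquad \Lambda=\Lambda_0\otimes\Sym\cg .
\]
Functions on $U$ act on $K$ through $\Lambda_0$, which has weight zero. So by (S3), $K$ is a finitely generated bigraded $\Lambda$-module. By (S2), a spectral sequence with finitely many columns leads from the local cohomology modules $H^j_{(\cn)}(K)$ to the space in question. We show that these modules are bounded for every finitely generated bigraded $K$.

For $K=\Lambda$, the only nonzero one is
\[
\Lambda_0\otimes\Sym(\cm\oplus\cn^-)\otimes(\xi_1\cdots\xi_e)^{-1}\C[\xi_1^{-1},\dots,\xi_e^{-1}],
\]
where $\xi_1,\dots,\xi_e$ is a homogeneous basis of $\cn$. The weights of $\cn^-$ and of the $\xi_k^{-1}$ are negative. So the weights of this module are bounded above, and each weight space is finitely generated over $\Lambda_0\otimes\Sym\cm$. Hence it is bounded.

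For general $K$, take an exact sequence $0\to K'\to K''\to K\to0$ with $K''$ free of finite rank. The exact sequence $H^j_{(\cn)}(K'')\to H^j_{(\cn)}(K)\to H^{j+1}_{(\cn)}(K')$ gives the claim by descending induction on $j$.
\end{proof}

\subsection{The automorphic side}
The functor $E=\LL_G\Eis_P\LL_M^{-1}$ is $\QCoh(Z)$-linear, and its source is a module over $\QCoh(R/\check M)$. Since $\pi$ is smooth and affine, $\IndCoh_\Nilp(R/\check M)$ is the category of $\pi_*\cO$-modules in $\IndCoh_\Nilp(Z)$. Therefore $E$ lifts canonically to a $\QCoh(R/\check M)$-linear functor
\[
\mathbf E_P\colon\IndCoh_\Nilp(Y)\to\IndCoh_\Nilp(R/\check M),\qquad \pi_*\mathbf E_P=E .
\]
In the same way, (L3) lifts to a linear isomorphism
\begin{equation}\label{eq:temp}
\Psi\mathbf E_P\cong\Psi i_* .
\end{equation}

\begin{proposition}\label{pr:aut}
For $F\in\Coh_\Nilp(Y)$, the object $\mathbf E_P(F)$ is bounded.
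\end{proposition}

\begin{proof}
Fix $c\in\Coh_\Nilp(Z)$. The compact object $\LL_G^{-1}c$ is $!$-extended from a quasi-compact open substack of $\Bun_G$ \cite{DG1}. For a $P$-reduction of a bundle in this substack, $\mathfrak n_{\mathcal P}$ is a subbundle of the adjoint bundle, so its degree is bounded above. By (L2) and \eqref{eq:degree}, there is therefore $w_0$ such that
\[
\RHom(c,p_*q^*F')=0\qquad\text{for all $F'\in\IndCoh_\Nilp(Y)$ of weight less than $w_0$.}
\]

We may assume that $F$ has a single weight $f$. Let $V$ be an irreducible $\check M$-module of weight $-w$. By \eqref{eq:isotypic} and (L4), the space $(V\otimes H(c,\mathbf E_PF))^{\check M}$ is the cohomology of a filtered complex with graded pieces
\[
\RHom\bigl(c,\ p_*q^*(V\otimes\mathcal U_m\otimes F)\bigr),\qquad 0\leq m\leq f-w-w_0 .
\]
For large $w$ there are no such $m$, so the weights are bounded above.

For fixed $w$ there are finitely many $m$. The coherent objects $V\otimes\mathcal U_m\otimes F$ are bounded below independently of $V$. Moreover, $q^*$ has finite amplitude, $p_*$ is left t-exact, and $c$ is bounded above. So the graded pieces are bounded below independently of $V$. The same then holds for the weight $w$ part of $H(c,\mathbf E_PF)$.
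\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The space of linear natural transformations $\mathbf E_P\to i_*$ is a limit of mapping spaces from $\mathbf E_P(F)$ to $i_*F'$, with $F$ and $F'$ compact. Since $i_*F'$ is coherent, \eqref{eq:psi} shows that $\Psi$ does not change these spaces. So \eqref{eq:temp} lifts to a linear transformation $\mathbf E_P\to i_*$.

By Proposition~\ref{pr:aut} and Lemma~\ref{lem:nak}, it factors through a transformation $\mathbf E_P\to\Gamma_{\cp}i_*$. Its cone on a compact object is bounded, by Propositions~\ref{pr:spec} and~\ref{pr:aut}. The cone is also killed by $\Psi$, because $\Psi\Gamma_{\cp}=\Psi$. So it vanishes by Lemma~\ref{lem:nak}. Both functors preserve colimits, and hence
\begin{equation}\label{eq:lifted}
\mathbf E_P\cong\Gamma_{\cp}\,i_* .
\end{equation}
It remains to apply $\pi_*$.
\end{proof}

\section{The algebra of operators}\label{sec:operators}

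In this section we apply Theorem~\ref{thm:main} to $\cF_\sigma$ and construct the action of $\fL$.

\subsection{The eigensheaf}
Since $\Pi$ lies in no proper parabolic of $\check M$, the groups $\Pi$ and $S$ are reductive, and $\fs\cap\cm$ is the center of $\cm$. Thus $\gamma$ is a regular cocharacter of $S$, and $\fs\cap\cp$ is a Borel subalgebra with nilradical $\fu$. We have $\fh^0=\fs$, while $\fh^2$ is the space of coinvariants $\cg_\Pi=\fs^*$.

The object $\LL_M\cF_\sigma=\Xi\sigma_*\C$ is the direct image of $\Gamma_0\C_z$ along $R_M\to Y$. By (S1) and (S2),
\begin{equation}\label{eq:gamma0}
i_*\Gamma_0=\Gamma_{\cm^\perp}i_* .
\end{equation}
The skyscraper $\C_z$ on $R$ has singular support in $\{z\}\times\fs$, and $\cp\cap\cm^\perp\cap\fs=\fu$. So Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:eigen}
\LL_G\Eis_P(\cF_\sigma)\cong\varpi_*\Gamma_{\cp}\Gamma_{\cm^\perp}\Gamma_\fs\C_z=\varpi_*\Gamma_\fu\C_z .
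\end{equation}

\subsection{Local cohomology of $\fL$-modules}
Let $\hat Z$ and $\hat R$ be the formal completions of $Z$ and $R$ along the maps from a point given by $\sigma$ and $z$. The map $u\colon\hat R\to\hat Z$ is a torsor for the formal group of $\check G$.

The tangent Lie algebra of $\hat Z$ is $\fL$. By \cite[Vol.~II, Ch.~7]{GR}, the $!$-fiber identifies $\IndCoh(\hat Z)$ with $\fL$-modules. Under such identifications, $!$-pullback is restriction and direct image is induction. The operator $\xi\in\cg$ acts on the cohomology of the fiber through its class in $\fh^2$ \cite[\S6.1]{AG}.

We view $\IndCoh(\hat R)$ as the subcategory of $\IndCoh(R)$ supported at $z$. The projector onto it commutes with the localizations in (S2).

\begin{lemma}\label{lem:loc}
For $\xi\in\cg$ there is a localization functor $N\mapsto N[\xi^{-1}]$ on $\fL$-modules such that $u^!(N[\xi^{-1}])=(u^!N)[\xi^{-1}]$.
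\end{lemma}

\begin{proof}
Let $\mathcal T\subset\IndCoh(\hat R)$ be the kernel of localization at $\xi$. Since $u$ is a torsor for a formal group, $u^!u_*A$ has an exhaustive filtration with graded pieces $\Sym^k\cg\otimes A$. So $u^!u_*$ preserves $\mathcal T$.

Let $\mathcal T'$ be generated under colimits by $u_*\mathcal T$. Every $N$ fits in a functorial triangle $N'\to N\to N''$ with $N'\in\mathcal T'$ and $N''$ right orthogonal to $\mathcal T'$. Then $u^!N'\in\mathcal T$, and $u^!N''$ is right orthogonal to $\mathcal T$ by adjunction. Hence $u^!N''=(u^!N)[\xi^{-1}]$.
\end{proof}

The cohomology of $N[\xi^{-1}]$ is $H^*(N)[\xi^{-1}]$. The $\fh$-action on it is the unique one extending the action on $H^*(N)$, because $[\fh,\xi]\subset\fh^2$ commutes with $\xi$. We define $R\Gamma_\fu$ as the composite of the functors $N\mapsto\operatorname{fib}(N\to N[\xi^{-1}])$ over a basis of $\fu^\perp\subset\cg$. This basis generates the ideal of $\fu$ in $\C[\fs]$, and $u^!R\Gamma_\fu=\Gamma_\fu u^!$.

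\begin{proof}[Proof of Theorem~\ref{thm:eigen}]
The first claim is \eqref{eq:eigen}, and finite generation is (S3). Write $c'=\LL_Gc$. By Serre duality, $N(c)$ is the $!$-fiber of $\DD c'$ at $\sigma$. This makes it an $\fL$-module.

Consider the symmetric pairing $\langle A,A'\rangle=R\Gamma(R,A\otimes^!A')$, which equals $\RHom(\DD A,A')$ for coherent $A$. By (S2) and (S3), it vanishes if $\Gamma_\fu A=A$ and $\Gamma_\fu A'=0$. Hence $\Gamma_\fu$ is self-adjoint, and
\[
\RHom(\varpi^*c',\Gamma_\fu\C_z)
=\langle\varpi^!\DD c',\Gamma_\fu\C_z\rangle
=z^!\,\Gamma_\fu\varpi^!\DD c'
=R\Gamma_\fu N(c).
\]
An object of $D(\Bun_G)$ is the same as an exact contravariant functor from compact objects to complexes. We have lifted the functor represented by $\Eis_P(\cF_\sigma)$ to $\fL$-modules. This gives the action.
\end{proof}

\section{The symplectic dual variety}\label{sec:dual}

In this section we construct the spinor bundle, describe it as an induced module, and show that its local cohomology lies in one degree.

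\subsection{The spinor bundle}
For $y\in\Phi$, let $\cq_y\subset\cg$ be the corresponding parabolic subalgebra. Since $\Pi$ is reductive, $\Phi$ is smooth and $\fs$ surjects onto $T_y\Phi=(\cg/\cq_y)^\Pi$. So each connected component of $\Phi$ is a partial flag variety of $S^\circ$. We treat one component at a time and write $d$ for its dimension. Let $\mathrm{pr}\colon T^*\Phi\to\Phi$ be the projection.

The functors $V\mapsto H^j(C,V_\sigma)$ are exact on $\Pi$-modules. In particular, the spaces $\fh_y=H^*(C,(\cq_y)_\sigma)$ are subalgebras of $\fh$, and they form a subbundle of $\fh\otimes\cO_\Phi$.

Apply the functor $H^1$ fiberwise to $TX^\vee|_{T^*\Phi}$ and to its vertical subbundle. We get vector bundles $\cV\supset\cV_0$ on $T^*\Phi$. The cup product and the symplectic form $\Omega$ give a nondegenerate symmetric form on $\cV$, for which $\cV_0$ is maximal isotropic. Over $T_y^*\Phi$, the quotient $\cV/\cV_0$ is trivial with fiber $\fh^1/\fh^1_y$.

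\begin{definition}
Let $\Cliff$ be the Clifford algebra of $\cV$, with relations $vv'+v'v=\langle v,v'\rangle$. We put $\Spin=\Cliff/\Cliff\cdot\cV_0$.
\end{definition}

Up to a line bundle, this is the spinor bundle of \cite{KO}. At a point $t\in T^*\Phi$, the infinitesimal action $\cg\to T_tX^\vee$, $a\mapsto a_t$, is $\Pi$-equivariant. So it induces a map $\fh^1\to\Gamma(\cV)$. Let $\fh^2$ act by functions through $\mu$. We choose the sign of $\Omega$ so that $\Omega(a_t,b_t)=\langle\mu(t),[a,b]\rangle$. This identity says that the two maps define an $S$-equivariant homomorphism
\[
U(\fh^{\geq1})\to\Gamma(T^*\Phi,\Cliff).
\]
Together with the derivative of the $S$-action, this gives an action of $\fh$ on the sheaf $\Spin\otimes K_\Phi\otimes\cW$.

Let $\mathcal I$ be the quotient of $U(\fh^{\geq1})\otimes\cO_\Phi$ by the left ideal generated by the subbundle with fibers $\fh_y^{\geq1}$. By the Poincar\'e--Birkhoff--Witt (PBW) theorem, it is a vector bundle in each degree, with fibers
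\[
\mathcal I_y=U(\fh^{\geq1})\otimes_{U(\fh_y^{\geq1})}\C .
\]

\begin{proposition}\label{pr:spin}
Acting on the section $1$ gives an isomorphism $\mathcal I\cong\mathrm{pr}_*\Spin$.
\end{proposition}

\begin{proof}
On $T^*_y\Phi$ the moment map annihilates $\cq_y$, and $\cq_y$ acts by vertical vectors. So $\fh_y^2$ and $\fh^1_y$ kill the section $1$, and the map is well defined. Filter both sides by the number of odd generators. Over $y$, the associated graded map is
\[
\Sym(\fh^2/\fh^2_y)\otimes\textstyle\bigwedge(\fh^1/\fh^1_y)\to\C[T_y^*\Phi]\otimes\bigwedge(\fh^1/\fh^1_y).
\]
It is an isomorphism, since $\fh^2/\fh_y^2=(\cg/\cq_y)_\Pi=T_y\Phi$.
\end{proof}

We grade $\mathrm{pr}_*\Spin\otimes K_\Phi\otimes\cW$ by the grading of $\mathcal I$, with $K_\Phi$ placed in degree $-d$.

\subsection{Cohomology with support in $L$}
The following argument with attracting cells is the one used in \cite{Ch}.

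\begin{lemma}\label{lem:one}
For a vector bundle $\mathcal G$ on $T^*\Phi$, we have $H^j_L(T^*\Phi,\mathcal G)=0$ unless $j=d$.
\end{lemma}

\begin{proof}
The subspace $\fu$ is the annihilator of a Borel subalgebra of $\fs$. So $L$ is the disjoint union of the conormal bundles of the Schubert cells. Each of these is smooth, affine and of codimension $d$, so local cohomology along it lies in degree $d$. Order the cells so that the initial unions are closed, and apply the long exact sequences.
\end{proof}

\section{Cohomology of the constant term}\label{sec:CT}

In this section we identify $\Spin$ with the cohomology of the dualizing complex of a derived fixed locus, and deduce Theorem~\ref{thm:CT}. The maps $p$ and $q$ now refer to $\check Q$.

\subsection{The derived fixed locus}
Put $c=\Eis_{Q,!}(\LL_{M_Q}^{-1}\cW^\vee)$. By (L2), $\LL_Gc=p_*q^*\cW^\vee$. This is coherent, with Serre dual $p_*(q^*\cW\otimes\omega)$. By adjunction and Theorem~\ref{thm:eigen},
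\begin{equation}\label{eq:CT}
\CT_Q\bigl(\Eis_P(\cF_\sigma);\cW\bigr)=H^*\bigl(R\Gamma_\fu N(c)\bigr).
\end{equation}

Let $\mathbf\Phi$ be the derived fiber of $p$ over $\sigma$. Its classical part is $\Phi$. An open subset $U\subset\Phi$ defines an open subset of $\hat Z\times_Z\LS_{\check Q}$. Let $N(U)$ be the direct image of $\cW\otimes\omega$ from this subset to $\hat Z$. By base change, $N(U)$ is an $\fL$-module with underlying complex $R\Gamma(U,\cW\otimes\omega_{\mathbf\Phi})$, and $N(\Phi)=N(c)$.

Hence $\fh$ acts on the graded sheaf $\cE=\mathcal H^*(\cW\otimes\omega_{\mathbf\Phi})$ on $\Phi$. The action of $\fh^0$ is the derivative of the $S$-action, because $\fs\to\fL$ is induced by the map $BS\to Z$. The action of $\fh^{\geq1}$ is $\cO_\Phi$-linear by the Leibniz rule, since $\cO_{\mathbf\Phi}$ has no cohomology in positive degrees.

The sheaves $\mathcal H^{-j}(\cO_{\mathbf\Phi})$ are coherent and $S$-equivariant, hence locally free. Dualizing the Postnikov tower, we find
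\[
\cE^{j-d}=\mathcal H^{-j}(\cO_{\mathbf\Phi})^\vee\otimes K_\Phi\otimes\cW .
\]
So $\cE$ is a vector bundle in each degree, and its lowest term is $\cE^{-d}=K_\Phi\otimes\cW$.

\begin{proposition}\label{pr:E}
Acting on $\cE^{-d}$ gives an isomorphism $\mathcal I\otimes K_\Phi\otimes\cW\cong\cE$.
\end{proposition}

\begin{proof}
Fix $y\in\Phi$, and let $N_y$ be the fiber of the map $N(\Phi)\to N(\Phi\setminus y)$. We compute its cohomology in two ways.

\emph{Step 1: As an induced module.}
The module $N_y$ is the direct image of $\cW\otimes\omega$ from the formal completion of $\LS_{\check Q}$ along $y$. The tangent Lie algebra of this completion is $\fL_y=R\Gamma(C,(\cq_y)_\sigma)$. Thus $N_y=U(\fL)\otimes_{U(\fL_y)}\cW_y$. By the PBW theorem, $U(\fh)$ is free over $U(\fh_y)$, so
\begin{equation}\label{eq:ind}
H^*(N_y)=U(\fh)\otimes_{U(\fh_y)}\cW_y .
\end{equation}
Here $\fh_y^{\geq1}$ kills $\cW_y$ for degree reasons.

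\emph{Step 2: As local cohomology.}
Since $\cE$ is locally free, $H^*(N_y)=H^d_y(\Phi,\cE)[-d]$. Let $\Sigma$ be the subspace annihilated by the maximal ideal of $y$. As a $U(\fh^{\geq1})$-module, $\Sigma$ is the fiber of $\cE\otimes K_\Phi^{-1}$ at $y$.

The subspace $1\otimes\cW_y$ of \eqref{eq:ind} is the image of the $!$-fiber at $y$, so it lies in $\Sigma$. By dimension, it is the whole lowest term of $\Sigma$. It follows that $\Sigma$ contains $U(\fh^{\geq1})(1\otimes\cW_y)$, which is $\mathcal I_y\otimes\cW_y$ by the PBW theorem.

\emph{Step 3: Comparison.}
Choose $a_1,\dots,a_d\in\fs$ giving a basis of $T_y\Phi$, and let $a^\nu$ denote the ordered monomials. Filter $H^d_y(\Phi,\cE)$ by the annihilators of the powers of the maximal ideal. The associated graded is $\Sym(T_y\Phi)\otimes\Sigma$, and the $a_k$ act on it by multiplication. Therefore $H^*(N_y)=\bigoplus_\nu a^\nu\Sigma$.

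On the other hand, \eqref{eq:ind} gives $H^*(N_y)=\bigoplus_\nu a^\nu(\mathcal I_y\otimes\cW_y)$. Hence $\Sigma=\mathcal I_y\otimes\cW_y$.

So on every fiber, the map $U(\fh^{\geq1})\otimes\cE^{-d}\to\cE$ is the quotient by the left ideal generated by $\fh^{\geq1}_y$. In each degree it is a map of vector bundles on a reduced scheme, and the proposition follows.
\end{proof}

\subsection{Passing to local cohomology}

\begin{proof}[Proof of Theorem~\ref{thm:CT}]
Propositions~\ref{pr:spin} and~\ref{pr:E} give an isomorphism $\cE\cong\mathrm{pr}_*(\Spin\otimes K_\Phi\otimes\cW)$. It respects $\fh^{\geq1}$ and $S$, and hence $\fh$.

Choose a finite affine cover of $\Phi$, with intersections $U_J$. Let $\xi_I$ run through the products of subsets of our basis of $\fu^\perp$. Then $R\Gamma_\fu N(\Phi)$ is the total complex of the finite diagram of $\fL$-modules $N(U_J)[\xi_I^{-1}]$. The first page of the resulting spectral sequence of $\fh$-modules is the \v Cech complex with terms $\cE(U_J)[\xi_I^{-1}]$.

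The basis of $\fu^\perp$ cuts out $L$ in $T^*\Phi$. So the second page is $H^*_L(T^*\Phi,\Spin\otimes K_\Phi\otimes\cW)$. By Lemma~\ref{lem:one}, it has a single nonzero column for each component of $\Phi$. There are therefore no further differentials and no extension problem. Summing over the components and using \eqref{eq:CT} completes the proof.
\end{proof}

\section{The functional equation and the regular case}\label{sec:FE}

In this section we vary the support condition in Theorem~\ref{thm:main}.

\subsection{Changing the parabolic}
Formula \eqref{eq:lifted} gives a functional equation with no hypothesis on the argument:
\[
\Gamma_{\cp'}\mathbf E_P\cong\Gamma_{\cp\cap\cp'}\,i_*\cong\Gamma_{\cp}\mathbf E_{P'} .
\]
The next lemma says when the projectors can be removed.

\begin{lemma}\label{lem:open}
Let $\fa\subset\fa'$ be $\check M$-stable subspaces of $\cg$. Let $Y^\circ\subset Y$ be an open substack on which $H^0(C,\fa_\tau)=H^0(C,\fa'_\tau)$. If $F$ is a direct image from $Y^\circ$, then $\Gamma_\fa i_*F\to\Gamma_{\fa'}i_*F$ is an isomorphism.
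\end{lemma}

\begin{proof}
Let $j$ be the embedding of the complement of $i(Y\setminus Y^\circ)$ in $R/\check M$. Then $i_*F=j_*\cO\otimes i_*F$. The projectors are linear, so it suffices to check the claim on this complement. There the singular support of $\Gamma_{\fa'}i_*F$ consists of pairs $(\tau,a)$ with $\tau\in Y^\circ$ and $a\in H^0(C,\fa'_\tau)$. By assumption $a\in\fa$. So $\Gamma_\fa$ does not change this object.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FE}]
The $\check M$-module $\cp\cap\cp'$ has complements in $\cp$ and $\cp'$. The substack $Y^\circ$ is the locus where both complements have no horizontal sections, so it is indeed open. For (1), apply Lemma~\ref{lem:open} to $\cp\cap\cp'\subset\cp$ and to $\cp\cap\cp'\subset\cp'$, and use Theorem~\ref{thm:main}.

For (2), note that $\fu$ and $\fu'=\fs\cap\cn'$ are nilradicals of Borel subalgebras of $\fs$. So some $g\in S$ carries $\fu$ to $\fu'$. This element acts on $R$ over $Z$, fixes $z$, and takes $\Gamma_\fu\C_z$ to $\Gamma_{\fu'}\C_z$. Now use \eqref{eq:eigen}.
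\end{proof}

\subsection{Regular sheaves}
Let $P=B$. For a root $\alpha$ of $\check G$, let $\cN_\alpha$ be the vector bundle on $Y^{\mathrm{reg}}$ with fibers $H^1(C,\alpha(\tau))$. Put $\cN=\bigoplus_\alpha\cN_\alpha$. These bundles act on regular objects of $D(\Bun_T)$. We use the decomposition and hard Lefschetz theorems for projective direct images of semisimple holonomic D-modules \cite{Mo}.

\begin{lemma}\label{lem:conv}
If $\cF$ is a semisimple holonomic regular D-module in degree zero, then so is $\bigwedge^k\cN\otimes\cF$.
\end{lemma}

\begin{proof}
Since $\bigwedge^k\cN$ is a summand of $\cN^{\otimes k}$, it suffices to treat $\cN_\alpha\otimes\cF$ for simple $\cF$. Let $h\colon C\times\Bun_T\to\Bun_T$ be the Hecke translation for $\alpha$. It is smooth with connected fibers, so $h^!\cF[-1]$ is simple. The object $\cN_\alpha\otimes\cF$ is its direct image along $C$, and is therefore semisimple.

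This direct image lies in degree zero unless $h^!\cF[-1]$ is pulled back from $\Bun_T$. In that case, take a geometric point $\tau$ at which $\LL_T\cF$ has nonzero derived fiber $V$. Then $\alpha(\tau)\otimes V$ is constant on $C$, so $\alpha(\tau)$ is trivial. This contradicts regularity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Write $\LL_T\cF=\Xi F$ and $\mathcal K=\Eis_B(\cF)$.

\emph{Step 1: The spectral image.}
By \eqref{eq:gamma0}, we have $\Gamma_{\cp}i_*\Xi F=\Gamma_{\cn}i_*\Xi F$. By Lemma~\ref{lem:open} for $0\subset\cn$, this equals $\Gamma_0i_*\Xi F$. So Theorem~\ref{thm:main} gives $\LL_G\mathcal K=\Xi\iota_*F$, and
\[
\RHom(\mathcal K,\mathcal K)=\RHom_{\QCoh(Y^{\mathrm{reg}})}(\iota^*\iota_*F,F).
\]

\emph{Step 2: Endomorphisms.}
The monodromy of a point of $Y^{\mathrm{reg}}$ has connected centralizer $\check T$. So the $\check T$-reductions of the induced local system form a $W$-torsor. On $Y^{\mathrm{reg}}$, the relative cotangent complex of $\iota$ is $\cN^\vee[1]$. Hence $Y^{\mathrm{reg}}\times_ZY^{\mathrm{reg}}$ is a disjoint union of derived thickenings of the graphs of the elements $w\in W$. The structure sheaf of each has a finite decreasing filtration with graded pieces $\bigwedge^k\cN^\vee[k]$.

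By base change, $\RHom(\mathcal K,\mathcal K)$ has a finite increasing filtration with graded pieces
\[
\bigoplus_{w\in W}\RHom\bigl(w\cF,\ \textstyle\bigwedge^k\cN\otimes\cF\bigr)[-k],\qquad k\geq0 .
\]
By Lemma~\ref{lem:conv}, the $k$-th piece lies in degrees $\geq k$. The piece with $k=0$ is a subcomplex, so
\begin{equation}\label{eq:end}
\Hom^{<0}(\mathcal K,\mathcal K)=0,\qquad \Hom^0(\mathcal K,\mathcal K)=\bigoplus_{w\in W}\Hom(w\cF,\cF).
\end{equation}

\emph{Step 3: Concentration in one degree.}
We pass to the self-dual normalization. The sheaf $\mathrm{IC}$ is universally locally acyclic over $\Bun_T$. Hence the sheaf being pushed forward is the intermediate extension of the pullback of $\cF$ to $\Bun_B$ \cite[\S\S5, 7]{BG1}, and so it is simple.

Over a quasi-compact open substack of $\Bun_G$, the map $\tilde p$ is projective on the relevant component. There $\mathcal K$ is the sum of its shifted cohomology modules, these are semisimple, and $\mathcal H^{-k}\cong\mathcal H^k$. The Hom spaces over such substacks are finite-dimensional, so the splittings can be chosen compatibly and extend to $\Bun_G$.

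If $\mathcal H^k\neq0$ for some $k>0$, a common simple summand of $\mathcal H^{k}$ and $\mathcal H^{-k}$ gives a nonzero map $\mathcal K\to\mathcal K[-2k]$. This contradicts \eqref{eq:end}. So $\mathcal K$ is semisimple and lies in degree zero, and \eqref{eq:end} gives the dimension of its endomorphism algebra.
\end{proof}

\begin{thebibliography}{FFKM}

\bibitem[AG]{AG} D.~Arinkin, D.~Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015), 1--199.

\bibitem[BIK]{BIK} D.~Benson, S.~Iyengar, H.~Krause, \emph{Local cohomology and support for triangulated categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem[Br]{Br} A.~Braverman, \emph{Spaces of quasi-maps into the flag varieties and their applications}, Proc. ICM 2006, arXiv:math/0603454.

\bibitem[BFGM]{BFGM} A.~Braverman, M.~Finkelberg, D.~Gaitsgory, I.~Mirkovi\'c, \emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. 8 (2002), 381--418.

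\bibitem[BG1]{BG1} A.~Braverman, D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002), 287--384.

\bibitem[BG2]{BG2} A.~Braverman, D.~Gaitsgory, \emph{Deformations of local systems and Eisenstein series}, arXiv:math/0605139.

\bibitem[Ca]{Ca} J.~Campbell, \emph{Nearby cycles of Whittaker sheaves on Drinfeld's compactification}, arXiv:1702.04375.

\bibitem[Ch]{Ch} I.~Chaban, \emph{Symplectic duality for the constant term of the geometric Eisenstein series}, arXiv:2606.20277.

\bibitem[DG1]{DG1} V.~Drinfeld, D.~Gaitsgory, \emph{Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, arXiv:1112.2402.

\bibitem[DG2]{DG2} V.~Drinfeld, D.~Gaitsgory, \emph{Geometric constant term functor(s)}, Selecta Math. 22 (2016).

\bibitem[FH]{FH} J.~F{\ae}rgeman, A.~Hayash, \emph{Parabolic geometric Eisenstein series and constant term functors}, arXiv:2507.13930.

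\bibitem[FFKM]{FFKM} B.~Feigin, M.~Finkelberg, A.~Kuznetsov, I.~Mirkovi\'c, \emph{Semiinfinite flags II. Local and global intersection cohomology of quasimaps' spaces}, arXiv:alg-geom/9711009.

\bibitem[FW]{FW} E.~Frenkel, E.~Witten, \emph{Geometric endoscopy and mirror symmetry}, Commun. Number Theory Phys. 2 (2008).

\bibitem[GLC3]{GLC3} J.~Campbell, L.~Chen, J.~F{\ae}rgeman, D.~Gaitsgory, K.~Lin, S.~Raskin, N.~Rozenblyum, \emph{Proof of the geometric Langlands conjecture III: compatibility with parabolic induction}, arXiv:2409.07051.

\bibitem[GLC5]{GLC5} D.~Gaitsgory, S.~Raskin, \emph{Proof of the geometric Langlands conjecture V: the multiplicity one theorem}, arXiv:2409.09856.

\bibitem[GR]{GR} D.~Gaitsgory, N.~Rozenblyum, \emph{A study in derived algebraic geometry}, Vols.~I, II, Math. Surveys Monogr. 221, Amer. Math. Soc., 2017.

\bibitem[KO]{KO} D.~Kazhdan, A.~Okounkov, \emph{$L$-function genera and applications}, arXiv:2311.17747.

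\bibitem[Mo]{Mo} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor D-modules}, Ast\'erisque 340 (2011).

\bibitem[Si]{Si} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I, II}, Publ. Math. IH\'ES 79, 80 (1994).

\end{thebibliography}
\end{document}
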